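# The average size of every Selmer group of elliptic curves over $\mathbb F_q(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$, and let $q$ be prime to $6n$ and large in terms of $n$. We prove that the average size of the $n$-Selmer group of all elliptic curves over $\mathbb F_q(t)$, ordered by height, is the sum of the divisors of $n$. This is the Bhargava–Shankar conjecture for these fields. We also compute each higher moment for large fixed $q$, and show that the average rank is at most $\frac12+o(1)$ as $q\to\infty$.

## 1. Introduction

An elliptic curve over $K=\mathbb F_q(t)$ has *height* $d$ if its minimal discriminant has degree $12d$. Write $\operatorname{Avg}_d$ for the average over isomorphism classes of height $d$.

Bhargava and Shankar [BS] conjectured that $|\operatorname{Sel}_n(E)|$ has average $\sum_{m\mid n}m$. More generally, the heuristics of [PR] and [BKLPR] predict that the average number of surjections from $\operatorname{Sel}_n(E)$ onto a finite $\mathbb Z/n$-module $H$ is $|\operatorname{Sym}^2H|$. Here $\operatorname{Sym}^2H=(H\otimes H)/\langle x\otimes y-y\otimes x\rangle$.

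**Previous results.**

- For $n\le5$, Bhargava and Shankar computed the average over $\mathbb Q$. Over function fields, upper bounds are due to de Jong [dJ] for $n=3$ and Hồ–Lê Hùng–Ngô [HLN] for $n=2$.
- Bhargava, Shankar and Wang [BSW] proved the conjecture for $n\le5$ over all global fields of characteristic not $2,3,5$. They bounded the average rank by $1.05$.
- Landesman [La] and Feng–Landesman–Rains [FLR] treated all $n$, but let $q\to\infty$ *before* $d\to\infty$.
- Landesman and Levy [LL], building on [EL], computed the moments for odd $n$ and large fixed $q$, but in *quadratic twist families*.

To my knowledge, for the family of all elliptic curves, no case with $n\ge6$ was known over any fixed global field.

**Theorem A.** Let $n\ge2$ and let $H$ be a finite $\mathbb Z/n$-module. There are $q_0,\gamma>0$, depending only on $n$ and $H$, such that for $q\ge q_0$ prime to $6n$,
$$\operatorname{Avg}_d|\operatorname{Surj}(\operatorname{Sel}_n(E),H)|=|\operatorname{Sym}^2H|+O(q^{-\gamma d})\qquad(d\to\infty).$$
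In particular $\operatorname{Avg}_d|\operatorname{Sel}_n(E)|\to\sum_{m\mid n}m$ for every $q\ge q_0(n)$ prime to $6n$.

**Theorem B.** Let $\ell$ be an odd prime, and let $q\ge q_0(\ell)$ be prime to $6\ell$. As $d\to\infty$, root numbers are equidistributed, and
$$\limsup\operatorname{Avg}_d\operatorname{rank}E(K)\le\frac12+\frac1{\ell-1}.$$
The curves of rank $0$ have lower density at least $\frac12-\frac1{2(\ell-1)}$. Those of rank at least $2$ have upper density at most $\frac1{2(\ell-1)}$.

The method gives nothing for small $q$ or for number fields, and it does not produce points on curves of root number $-1$.

**Method.** Fisher [Fi] constructs the invariants of genus one models without writing them down. They are the invariants $c_4,c_6$ of a pair $(C,\omega)$, and they are graded by rescaling $\omega$. He controls them using one special family and the nodal degenerations.

Following Fisher, we work over the $(c_4,c_6)$-plane, and we view Selmer elements without equations as torsors over it. Rescaling $\omega$ lets us detect the low-degree cohomology of their moduli space along a special family $y^2=x^3+b(t)$. Comparison with curves that are nodal at a place $v$ of large degree then shows that changing the local condition at $v$ does not change the moments. This invariance determines the moments. The last step is in the spirit of the Markov model of [KMR]. We use none of Fisher's theorems.

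## 2. Conventions and tools

Let $k=\mathbb F_q$ have characteristic $p\nmid6n$, and let $\ell\ne p$ be prime. Write $H=\bigoplus_{i=1}^r\mathbb Z/n_i\neq0$, and put
$$\nu=2n,\qquad m_0=7(r+2).$$
Take $d$ large. Let $e$ be the largest multiple of $|(\mathbb Z/\nu)^\times|$ with $e\le d/(\nu^3+m_0+10)$. The letter $C$ denotes constants depending only on $n$ and $H$.

On $\mathbb A^2$ put $\Delta=4a^3+27b^2$ and $\lambda\cdot(a,b)=(\lambda^4a,\lambda^6b)$. Let $\mathcal E\to\mathbb A^2$ be the group scheme of smooth points of $y^2=x^3+ax+b$. For $p\nmid m$, the sheaf $\mathcal E[m]$ is tame along $\Delta=0$ and is the direct image of its restriction to $\Delta\ne0$.

Let $W=H^0(\mathbb P^1,\mathcal O(4d)\oplus\mathcal O(6d))$, of dimension $N=10d+2$. A point $w$ defines a Weierstrass surface $S_w$ with generic fibre $E_w$. This surface is smooth along a fibre exactly when $\operatorname{ord}\Delta\le1$ there, or when $a$ vanishes and $\operatorname{ord}b=1$ (type II). Near such fibres $\mathcal E[m]$ is universally locally acyclic over $W$. Let $\mathcal D\subset W$ be the divisor of singular surfaces.

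We use four standard facts. Torsion coefficients always have order prime to $p$.

**(F1)** If $\mathbb G_m$ acts on an affine space with positive weights, the cohomology of an equivariant complex equals its stalk at $0$.

**(F2)** If $\rho$ is a strict localization of a smooth morphism, or of a limit of smooth morphisms, then $R\rho_*\rho^*=\mathrm{id}$ after any base change. Hence extensions of, and torsors under, pulled-back lisse sheaves are pulled back.

**(F3)** For $Y$ smooth over a finite field, $H^i(Y_{\bar k},\mathbb Q_\ell)$ has weights $\ge i$. Compactly supported cohomology of any variety has weights $\ge0$ [De, §3.3]. So do the stalks of $Rf_*\mathbb Q_\ell$ for $f:Y\to Y'$ with $Y$ smooth, by alteration to a normal crossings compactification.

**(F4)** Let $T$ be strictly local with closed point $w$, and let $I\subset\mathbb P^1_w$ be finite. Let $F$ be a sheaf on $\mathbb P^1_T$ that is universally locally acyclic near $\mathbb P^1_w\setminus I$. Let $\mathbb D_u$ be the strict localization of $\mathbb P^1_T$ at $u\in I$.

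Take a $T$-scheme $Y$ and a complex $\mathcal A$ on $\mathbb P^1_Y$ that equals $F$ away from sections through $I$. Put $\Phi_u(\mathcal A)=R(\mathbb D_u\times_TY\to Y)_*\mathcal A$. Proper base change gives a triangle on $Y$, whose first term is constant:
$$R\Gamma_c(\mathbb P^1_w\setminus I,F)\to R\mathrm{pr}_*\mathcal A\to\bigoplus_{u\in I}\Phi_u(\mathcal A).$$
Thus $\Phi_u(F)$ commutes with change of $Y$ and with local change of $T$, since the other two terms do. This argument is Deligne's.

**Lemma 1.** Let $T$ be regular, excellent and strictly local. Let $T'\subset T$ be regular and closed, and let $D$ be a reduced divisor not containing $T'$. Let $Y\to T\setminus D$ be a connected finite étale Galois cover. Suppose that at each generic point of $T'\cap D$, the divisor $D$ is regular and $Y$ is tame along it, with ramification index prime to the intersection multiplicity. Then $Y|_{T'}$ is connected.

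*Proof.* The normalization of $T$ in $Y$ is normal and local. The preimage $Y'$ of $T'$ in it is cut out by $\operatorname{codim}T'$ equations. By Grothendieck's connectedness theorem [SGA2, XIII.2.1], if $Y'$ were reducible, two of its components would meet over a codimension one point of $T'$.

Off $D$, the scheme $Y'$ is regular. Over a generic point of $T'\cap D$, Abhyankar's lemma gives it a local equation $z^i=\pi^j$ with $\gcd(i,j)=1$, which is unibranch. So $Y'$ is irreducible. ∎

**Lemma 2.** Let $(R,\mathfrak a)$ be a henselian pair over $k$. For $x\in R^2$ and $y\in\mathfrak a\oplus\mathfrak a$, there are functorial isomorphisms $\mathcal E_x[m]\cong\mathcal E_{x+\Delta(x)y}[m]$, compatible for all $m$ prime to $p$.

*Proof.* Consider the universal case $(x,y)\in\mathbb A^4$, and strictly localize at a point of $y=0$. The two discriminants differ by a unit, and the two sheaves agree on $y=0$. By Lemma 1 this identification extends uniquely over $\Delta\neq0$, and then everywhere by direct image. By uniqueness, these extensions glue over the henselization along $y=0$. ∎

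## 3. The key estimate

Fix the following data:

- an effective divisor $\mathfrak m$ on $\mathbb P^1_k$ of degree $c<e$, whose support $\Sigma$ contains $\infty$;
- a point $w_0\in W(k)$ with $\operatorname{ord}_u\Delta(w_0)=\operatorname{ord}_u\mathfrak m-1$ for all $u\in\Sigma$;
- a place $v$ of degree $e$, with geometric points $v_1,\dots,v_e$;
- a primitive $\nu$-th root of unity in $k_v$, with conjugates $\zeta_1,\dots,\zeta_e$.

Let $\mathcal P\to\mathbb A^2$ be the étale scheme of points of exact order $\nu$ on $\mathcal E$. On the nodal curve with $(a,b)=(-3s^2,2s^3)$, a square root $\varrho$ of $3s$ identifies $\mathcal E$ with $\mathbb G_m$. A primitive root of unity $\zeta$ therefore defines a smooth closed divisor $\mathcal P_\zeta\subset\mathcal P$, with coordinate $\varrho\in\mathbb G_m$.

Let $X$ be the $k$-variety of tuples $(w,\lambda,P_1,\dots,P_e)$ such that:

- $\lambda\in(\mathcal O/\mathfrak m)^\times$ and $w\equiv\lambda\cdot w_0\pmod{\mathfrak m}$;
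- $S_w$ is smooth outside the fibres over $\Sigma$;
- $P_j\in\mathcal P$ lies over $w(v_j)$.

It is smooth of dimension $N-c$. The divisors $Z_j=\{P_j\in\mathcal P_{\zeta_j}\}$ cross normally. For $J\subset[e]=\{1,\dots,e\}$ put $Z_J=\bigcap_{j\in J}Z_j$.

Let $A$ be the sheaf $\mathcal E[\nu]$ on $X\times(\mathbb P^1\setminus\Sigma)$, extended by zero. It is locally acyclic over $X$, by tameness along $\Sigma$. Its fibrewise $H^0$ vanishes. Its $H^2$ vanishes when there is a type II fibre, hence everywhere, since the space of pairs $(w,\lambda)$ is connected. So $V=R^1\mathrm{pr}_*A$ is lisse and flat over $\mathbb Z/\nu$.

**Changing the local condition.** Consider $A$-torsors on the root stack of $\mathbb P^1$ of order $\nu$ at the points $v_j$, $j\in J$. Weil pairing with $P_j$ induces a $\mu_\nu$-torsor on the residual gerbe at $v_j$. Let $V^J$ classify such $A$-torsors together with trivializations of these $\mu_\nu$-torsors.

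Equivalently, $V^J=R^1\mathrm{pr}_*A^J$, where $A^J$ is the truncation $\tau_{\le1}$ of the direct image on $\mathbb P^1$ of the complex $[A\to\bigoplus_{j\in J}\mu_\nu]$.

The kernel of pairing with $P_j$ is $\langle P_j\rangle$, on good and nodal fibres alike. So $V^J$ is lisse, with graded pieces
$$\mu_\nu^J,\qquad V,\qquad\bigoplus_{j\in J}\operatorname{Hom}(\mu_\nu,\langle P_j\rangle).$$
Using $\zeta_j$ we obtain sections $\varepsilon_j$ of $V^J$ and residue maps $\operatorname{res}_j:V^J\to\mathbb Z/\nu$.

On $Z_j$, pairing with $P_j$ is zero at $v_j$, so the induced $\mu_\nu$-torsor is canonically trivial. Also $\langle P_j\rangle$ dies in the inertia coinvariants of $E_w[\nu]$. Hence there is a unique class $\eta_j$ with support at $v_j$ and residue $1$. For $j\in J$ this gives
$$V^J|_{Z_j}=V^{J\setminus j}\oplus(\mathbb Z/\nu)\varepsilon_j\oplus(\mathbb Z/\nu)\eta_j.\tag{1}$$

**Conditions at $\Sigma$.** Identify $A\otimes\mathbb Z/m$ with the $m$-torsion through multiplication by $\nu/m$. Fix
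$$\xi\in\Xi=\bigoplus_{u\in\Sigma}E_{w_0}(K_u)\otimes H.$$
It is represented by torsion points of order prime to $p$. Lift $\lambda$ linearly to a function near $\Sigma$, and apply Lemma 2 to $w_0$ and $\lambda^{-1}\cdot w$. This extends the torsion points, and their Kummer torsors, over the punctured henselian neighbourhood of $X\times\Sigma$. At each point of $X(k)$ it identifies $\Xi$ with the corresponding group for $E_w$.

Define $\mathcal T^J$ like $V^J\otimes H$, but using torsors off $\Sigma$ that are identified with $\xi$ near $\Sigma$. Since $H^2$ vanishes, $\mathcal T^J\to X$ is a torsor under $V^J\otimes H$.

Write $\operatorname{Fun}$ for $\overline{\mathbb Q}_\ell$-valued functions, and put $L^J=\operatorname{Fun}(\mathcal T^J)$, a lisse sheaf on $X$. By (1),
$$L^J|_{Z_j}=L^{J\setminus j}\otimes\operatorname{Fun}(H^2).$$
Fix a generic linear map $\theta:\operatorname{Fun}(H^2)\to\Theta=\overline{\mathbb Q}_\ell^{\,|H|}$. The genericity condition, given at the end of §4, depends only on $H$. Define three sheaves:

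- $\mathcal F^+\subset L^{[e]}$, the sections killed by $1\otimes\theta$ along every $Z_j$;
- $\mathcal F^0\subset L^\varnothing$, the sections vanishing along every $Z_j$;
- when $n=\ell$ is an odd prime, the Teichmüller lift $\mathcal F^{\det}$ of $\det(V/\ell V)$.

All three are equivariant for the scaling action of $\mathbb G_m$. The sheaf $\mathcal F^+$ has a resolution whose term in degree $i$ is
$$\bigoplus_{|J|=i}L^{[e]\setminus J}|_{Z_J}\otimes\Theta^{\otimes J}.\tag{2}$$
The sheaf $\mathcal F^0$ has a similar resolution by the sheaves $L^\varnothing|_{Z_J}$.

**Theorem 3.** For each of these sheaves $\mathcal F$, the cohomology $H^*(X_{\bar k},\mathcal F)$ has weights at least $(e-1)/2$ and total dimension at most $C^d$.

We prove this in §§4–6. To apply it, note that Frobenius fixes only $J=\varnothing$ and $J=[e]$. The latter term has sign $(-1)^e(-1)^{e-1}=-1$. By the trace formula and duality, the trace of inverse Frobenius on $H^*(X_{\bar k},\mathcal F^+)$ is
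$$q^{c-N}|\mathcal T^{[e]}(k)|-|H|\,q^{c+e-N}\,\bigl|(\mathcal T^\varnothing|_{Z_{[e]}})(k)\bigr|.$$
Subtracting $|H|$ times the corresponding trace for $\mathcal F^0$ cancels the nodal term. We obtain
$$\Bigl|\,|\mathcal T^{[e]}(k)|-|H|\,|\mathcal T^\varnothing(k)|\,\Bigr|\le C^dq^{N-c-(e-1)/4}.\tag{3}$$

## 4. Monodromy near one deep singularity

In this section we work over any algebraically closed field of characteristic $p$. Let $\tau$ be a coordinate at a point $v_0$, and let $m_0\le m\le d$. Suppose that
$$w_1\equiv(0,\text{unit}\cdot\tau^m)\pmod{\tau^{3m}}$$
and that $S_{w_1}$ is smooth away from $v_0$.

Let $T$ be the strict localization of $W$ at $w_1$. Using evaluation at $v_0$, put
$$X'=(T\setminus\mathcal D)\times_{\mathbb A^2}\mathcal P,\qquad Z'=(T\setminus\mathcal D)\times_{\mathbb A^2}\mathcal P_\zeta.$$
Both are connected, by (F1) and (F2). Define $V$ as before but with $\Sigma$ empty, and let $V^+$ be its modification at $v_0$.

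**Proposition 4.**

(a) The monodromy groups of $V$ on $X'$ and on $Z'$ coincide, and contain a reflection.

(b) Restriction followed by $\theta$ is an isomorphism
$$H^0(X',\operatorname{Fun}(V^+\otimes H))\to H^0(Z',\operatorname{Fun}(V\otimes H))\otimes\Theta.$$

We first need some algebra. Let $(U,Q)$ be a unimodular quadratic $\mathbb Z/n$-module. For $u$ isotropic and $\mu\perp u$, the Eichler transformation is
$$E(u,\mu)x=x+\langle u,x\rangle\mu-\langle\mu,x\rangle u-Q(\mu)\langle u,x\rangle u.$$
It is additive in $\mu$. For a subgroup $B\subset H$, the form $Q\in\operatorname{Sym}^2U^*$ induces a map $Q_B:U\otimes B\to\operatorname{Sym}^2B$.

**Lemma 5.** Let $M\subset U$ be a direct summand containing $g=2r+1$ orthogonal hyperbolic pairs $u_i,u_i'$. Let $\Gamma$ be a group of isometries that fixes $M^\perp$ pointwise. Suppose it contains $E(u_i,\mu)$ and $E(u_i',\mu)$ for all $i$ and all $\mu\in M$ orthogonal to the $i$-th pair.

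For each $B\subset H$ and each coset $\kappa$ of $M\otimes B$ in $M^\perp\otimes H+U\otimes B$, choose $y_\kappa\in M^\perp\otimes H$ with $\kappa\subset y_\kappa+U\otimes B$. Then the functions
$$F_{B,\psi,\kappa}(x)=1_\kappa(x)\,\psi(Q_B(x-y_\kappa)),$$
where $\psi$ runs over the characters of $\operatorname{Sym}^2B$, form a basis of $\operatorname{Fun}(U\otimes H)^\Gamma$.

*Proof.* The group $\Gamma$ acts trivially on $U/M$, so these functions are invariant. The set $M^\perp\otimes H+U\otimes B$ is defined by the condition $\langle M,x\rangle\subset B$. By triangularity in $B$, it suffices to show that the orbits with $\langle M,x\rangle=B$ correspond bijectively to the pairs $(\kappa,Q_B(x-y_\kappa))$.

Subtract $y_\kappa$ and write
$$x=\sum_i(u_i\otimes\alpha_i+u_i'\otimes\beta_i)+x_0,$$
with $x_0$ orthogonal to all the pairs. Then $Q_B(x)=\sum\alpha_i\beta_i+Q_B(x_0)$. Taking $\beta$ to generate $B$ shows that every pair occurs.

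The $E(u_i,u_j')$ generate $\mathrm{SL}_g$, acting on $\beta$ and dually on $\alpha$. Recall that $\mathrm{SL}_g(\mathbb Z)$ is transitive on the generating $g$-tuples of a finite abelian group that has fewer than $g$ generators. So we can arrange $\beta_i=0$ for $i>r$. Acting on the last $r+1$ coordinates, we can also arrange $\alpha_g=0$.

Now $E(u_g',\mu)$ changes only $\beta_g$, and changes it by an arbitrary element of $B$. Repeating, we make $\beta$ generate $B$, and then make it a prescribed generating tuple.

Next, the $E(u_i,\mu)$ with $\mu$ orthogonal to all the pairs fix $\beta$, and move $x_0$ arbitrarily in its class modulo $M\otimes B$.

Finally, the $E(u_i,u_j)$ fix $\beta$ and $x_0$, and add to $\alpha$ any alternating matrix times $\beta$. These vectors form the kernel of $\alpha\mapsto\sum\alpha_i\beta_i$, because $\operatorname{Sym}^2B$ is the quotient of $\mathbb Z^g\otimes B$ by the image of the alternating tensors. ∎

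*Proof of Proposition 4.*

**Step 1: comparison with characteristic zero.** Let $\tilde T$ be the strict localization at $w_1$ of $W$ over the Witt vectors. Let $\Gamma$ be the monodromy group of $V$ on $\tilde T\setminus\mathcal D$. Put $T'=\{p=a(v_0)=b(v_0)=0\}$.

At a generic point of $T'\cap\mathcal D$ the surface has a single ordinary double point. So $\mathcal D$ is regular there, and inertia acts by a Picard–Lefschetz reflection. There are two cases.

- The double point lies away from $v_0$. The intersection is transverse, because jets at distinct points are independent.
- The double point lies over $v_0$, so that $b'(v_0)=0\ne a'(v_0)$. Along $T'$, the nearby critical value of $x^3+ax+b$ is $-(b'(v_0)/a'(v_0))^3$ plus higher terms. The multiplicity is $3$.

By Lemma 1, the monodromy group on $T'\setminus\mathcal D$ is all of $\Gamma$. Allowing $\varrho=0$ embeds $Z'$ densely in a regular connected scheme that contains $T'\setminus\mathcal D$, and on which $V$ is lisse. So the monodromy groups on $Z'$ and $X'$ both equal $\Gamma$. This proves (a).

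**Step 2: $\Gamma$ is large.** Lift $w_1$ to characteristic zero, keeping its shape at $v_0$. The lifted surface has the single singularity $y^2=x^3+\tau^m$, and $W$ is versal for it. Let $L$ be its Milnor lattice.

The module $V$ is the reduction of the even unimodular lattice orthogonal to the fibre and the zero section. The vanishing cycle sequence reads
$$0\to H^1_c(\mathbb P^1\setminus v_0,\mathcal E_{w_1}[\nu])\to V\to L^*/\nu\to0.$$
Here $H^2_c$ vanishes as in §3, and the first group is unchanged by lifting because the ramification is tame. So the image $M$ of $L$ is a direct summand of $V$, and $M^\perp$ is the first group. By (F4), $\Gamma$ fixes $M^\perp$ pointwise.

The singularity deforms to $r+2$ singularities $y^2=x^3+\tau^7$, of type $E_{12}$. Each contributes two hyperbolic planes to $L$. Ebeling's theorem [Eb] says that, for a singularity deforming to $E_{12}$, the vanishing cycles are exactly the $\delta\in L$ with $\langle\delta,\delta\rangle=-2$ and $\langle\delta,L\rangle=\mathbb Z$.

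If such a $\delta$ is orthogonal to the $i$-th pair, then $\delta+u_i$ is also a vanishing cycle. The product of the two reflections is $E(u_i,\pm\delta)$. The same holds for $u_i'$. These $\delta$ span the orthogonal complement of the $i$-th pair, since they include $\mu+u_j-(1+Q(\mu))u_j'$ for every $j\ne i$ and every $\mu$ orthogonal to both pairs. Thus Lemma 5 applies to $(V,M,\Gamma)$ modulo $n$.

**Step 3: a quadratic form on $V^+$.** Let $A'\subset A$ be the kernel of pairing with $P$ at $v_0$. The Weil pairing on $A'$ vanishes at $v_0$. So cup product on the root stack takes values in $H^2_c(\mathbb P^1\setminus v_0,\mu_\nu)=\mathbb Z/\nu$.

Where the fibre at $v_0$ is good, $V^+=R^1\mathrm{pr}_*A'$. The resulting symmetric form extends over $X'$, since $V^+$ is lisse. It satisfies $\langle\varepsilon,\cdot\rangle=\pm\operatorname{res}$, and we normalize the sign of $\varepsilon$ to make this $+\operatorname{res}$.

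On $Z'$, the class $\eta$ is supported at $v_0$, and classes in $V$ are locally trivial there. Hence $\eta\perp V$. Subtract a multiple of the invariant form $\operatorname{res}\otimes\operatorname{res}$ to make $\eta$ isotropic. Then $V^+$ is the orthogonal sum of $V$ and the hyperbolic plane $\langle\varepsilon,\eta\rangle$. The formula $Q(x)=\langle x,x\rangle/2$ defines a quadratic form modulo $n$.

The monodromy group $\Gamma^+$ of $V^+$ preserves $Q$. It fixes $\varepsilon$, and it fixes $M^\perp$ by (F4). By Step 1 it contains $\Gamma$, acting trivially on the plane.

**Step 4: $\Gamma^+$ is large.** Work near a generic point of $T\times_{\mathbb A^2}\mathcal P_\zeta$ with an $I_2$ fibre at $v_0$. The Milnor disc of this fibre contains two nodal fibres $t_1,t_2$. On the disc, pairing with $P$ gives an exact sequence
$$0\to\mathbb Z/\nu\to A\to j_!\mu_\nu\to0,$$
where $j$ is the inclusion of the complement of $t_1,t_2$.

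A class $x\in\varepsilon^\perp$ therefore gives a constant $\mu_\nu$-torsor on the disc, trivialized at $v_0$, $t_1$ and $t_2$. Let $\omega_i(x)$ be the difference of the trivializations at $v_0$ and $t_i$. At a base point of $Z'$ with $t_1=v_0$, the function $\omega_1$ is the $\varepsilon$-coordinate. The difference $\omega_2-\omega_1$ is restriction to
$$H^1(\text{disc},A)=H^1(\text{disc},j_!\mu_\nu)\cong\mathbb Z/\nu.$$
So it is a unit times $\langle\delta,\cdot\rangle$, where $\delta$ is the vanishing cycle.

Inertia around $\mathcal D$ exchanges $t_1$ and $t_2$, and acts on $V$ as the reflection in $\delta$. Compose it with that reflection, which lies in $\Gamma$. The result agrees on $\varepsilon^\perp$ with $E(\varepsilon,\text{unit}\cdot\delta)$. The two are equal modulo $n$, since an isometry of $Q$ is determined by its restriction to $\varepsilon^\perp$.

The divisor $\mathcal D\cap\tilde T$ is irreducible, being the image of the regular local scheme of singular points. So all vanishing cycles are $\Gamma$-conjugate up to sign, and the conjugates of $\delta$ span $M$. Hence $\Gamma^+$ contains $E(\varepsilon,\mu)$ for every $\mu\in M$.

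Since $E(u_i,\varepsilon)=E(\varepsilon,u_i)^{-1}$, and likewise for $u_i'$, Lemma 5 applies to $(V^+,M\oplus\langle\varepsilon\rangle,\Gamma^+)$ modulo $n$.

**Step 5: the invariants.** Write elements of $V^+\otimes H$ as $x+\varepsilon\otimes\alpha+\eta\otimes\beta$. The basis of $\Gamma^+$-invariants given by Lemma 5 is
$$F_{B,\psi,\kappa}(x)\cdot1_{\beta=\beta_0}\,1_{\alpha\in\alpha_0+B}\,\psi((\alpha-\alpha_0)\beta_0),$$
where $\beta_0\in B$ and $\alpha_0$ runs over representatives of $H/B$.

For fixed $(B,\psi)$, the second factors span a subspace of $\operatorname{Fun}(H^2)$ of dimension $|B|\,|H/B|=|H|$. We require $\theta$ to be bijective on each of these finitely many subspaces. Since the $F_{B,\psi,\kappa}$ are a basis of the $\Gamma$-invariants, (b) follows. ∎

## 5. The weight bound in Theorem 3

We may enlarge $k$ in this section. Let $f:X\to W$ be the projection and put $\mathcal K=Rf_*\mathcal F$.

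Let $b_1$ be a binary form with divisor $m_0v+2\mathfrak m$. Choose a squarefree form $b_2$ prime to $b_1$, of the degree that makes
$$\Pi=\{(0,b_1b_2b_3):b_3\text{ a form of degree }2e+2c-1\}$$
a linear subspace of $W$. It has dimension $2e+2c$.

**Lemma 6.** There is a finite set $\mathfrak B$ of Weil numbers with the following property. At every closed point $w\in\Pi\setminus0$, each Frobenius eigenvalue on $H^i(\mathcal K_w)$ has weight at least $2e-i$, and is a root of unity times $\beta^{\deg w}$ for some $\beta\in\mathfrak B$.

*Proof.* Write $w=(0,b)$, and let $T$ be the strict localization of $W$ at $w$. Let $I$ be the set of multiple roots of $b$, with multiplicities $m_u$. It contains $\Sigma$ and the $v_j$, and
$$\sum_{u\in I}m_u\le\deg b_1+2\deg b_3\le(m_0+10)e\le d.$$
In particular $b$ also has a simple root.

**Step 1: local models.** Fix $u\in I$, with coordinate $\tau$ and multiplicity $m$. Rescale by a fixed unit near $u$ so that $w=(0,\tau^m)$. On $\mathbb D_u$, write $\Delta=\text{unit}\cdot D$, where $D\in\mathcal O(T)[\tau]$ is monic of degree $2m$.

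The remainders of $a$ and $b$ modulo $\tau^mD$ define a map $T\to T_u$. Here $T_u$ is the strict localization at $(0,\tau^m)$ of the space of pairs of polynomials of degree less than $3m$. Up to the rescaling, the derivative of this map is reduction modulo $\tau^{3m}$. Since $3\sum m_u\le4d$, these maps are jointly smooth.

By Lemma 2, the sheaf $\mathcal E[\nu]$ on $\mathbb D_u$ is pulled back from the local model. By (F4), so is $\Phi_u(\mathcal E[\nu])$.

Divide $I$ into blocks: block $j$ is $\{v_j\}$ for $1\le j\le e$, and block $0$ is the rest. Let $T_i$ be the strictly localized product of the local models in block $i$.

The conditions defining $X$ can be read on these models. This is clear for the congruences, after absorbing the rescaling into $\lambda$, and for the $P_j$. It holds for smoothness because a singular point lies over a multiple root of $D$. Thus
$$X\times_WT=T\times_{\prod T_i}\prod X_i$$
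for suitable $X_i\to T_i$. As $w$ varies, only finitely many $X_i$ occur.

**Step 2: factorization.** Put $V_w=H^1_c(\mathbb P^1\setminus I,\mathcal E_w[\nu])$. The other compactly supported groups vanish, since there is a type II fibre.

The sheaves $H^0\Phi_u$ vanish. Indeed, their sum is contained in the kernel of $V_w\to R^1\mathrm{pr}_*\mathcal E[\nu]$. This kernel is zero where $a=0$ and $b$ is squarefree, because each Milnor disc then contains a cuspidal fibre. So it is zero on the connected scheme $T\setminus\mathcal D$, and hence everywhere.

On $X\times_WT$, (F4) now gives an exact sequence of flat lisse sheaves
$$0\to V_w\to V^J\to\bigoplus_{u\in I}H^1\Phi_u(A^J)\to0.$$
Let $V_i^J$ be the preimage of the summands in block $i$. It is $H^1$ of the fibre of
$$R\mathrm{pr}_*A^J\to\bigoplus_{u\notin\text{block }i}\Phi_u(A^J).$$
Modifying the sheaf at points outside block $i$ does not change this fibre. So $V_i^J$ is already defined over $T\times_{T_i}X_i$, where it is an extension of pullbacks from $X_i$. By (F2) it descends to $X_i$. Write $V_j^+$ or $V_j$ for $V_j^J$, according as $j\in J$ or not. The sheaf $V_0=V_0^J$ does not depend on $J$.

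In the same way, the elements of $\mathcal T^J$ that are trivial on the Milnor discs at all the $v_j$ form a $(V_0\otimes H)$-torsor $\mathcal T_0$, which descends to $X_0$. Addition presents $\mathcal T^J$ as the contracted product of $\mathcal T_0$ and the $V_j^J\otimes H$ over $V_w\otimes H$.

Decompose functions according to the characters $\chi$ of $V_w\otimes H$. The splitting (1) takes place inside $V_j^+$. We obtain $\mathcal F=\bigoplus_\chi\boxtimes_i\mathcal F_{i,\chi}$. For $\mathcal F^{\det}$, multiplicativity of the determinant gives a single such product. Smooth base change and the Künneth formula yield
$$\mathcal K_w=\bigoplus_\chi\bigotimes_{i=0}^eR\Gamma(X_i,\mathcal F_{i,\chi}).\tag{4}$$

Let $Y_i\to X_i$ be obtained by trivializing the sheaves $H^1\Phi_u(A)$ of block $i$, and then passing three times to the maximal abelian étale cover of exponent $\nu$. This is a finite cover that depends only on $X_i$. It trivializes all the lisse sheaves on $X_i$ used above.

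All these data are defined over finite fields, so (4) commutes with a power of Frobenius. Up to roots of unity, the eigenvalues on the factors therefore occur in the cohomology of the $Y_i$ or of their nodal divisors. This gives the finite set $\mathfrak B$. By (F3), every factor has weights $\ge0$.

**Step 3: degree zero.** Fix $j\ge1$. Let $w_1$ be a geometric generic point of the closed fibre of $T\to T_j$. It is generic among the points congruent to $w$ modulo $\tau^{3m}$, so §4 applies to it.

By (F2), invariants over $X_j$ and over its nodal divisor can be computed on $X'$ and $Z'$. There $V_j^+$ is a lisse subsheaf of $V^+$, compatibly with (1). So $\operatorname{Fun}(V_j^+\otimes H)$ is a direct summand of $\operatorname{Fun}(V^+\otimes H)$, compatibly with $\theta$. Proposition 4(b) gives
$$H^0(X_j,\mathcal F_{j,\chi})=0,\qquad H^1(X_j,\mathcal F_{j,\chi})\hookrightarrow\text{a sum of copies of }H^1(Y_j,\overline{\mathbb Q}_\ell).\tag{5}$$
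For $\mathcal F^0$, the same follows from Proposition 4(a). For $\mathcal F^{\det}$ it follows because a reflection has determinant $-1$ and $V/V_j$ is constant on $X'$.

**Step 4: degree one.** We claim that $H^1(Y_j,\mathbb Q_\ell)$ has weights $\ge1$. Restriction to a dense open set is injective on $H^1$. So we may replace $Y_j$ by its part over the complement of $\mathcal D\cup\{\Delta|_{\tau=0}=0\}$ in $T_j$, which is a tame cover.

Consider the affine space
$$W^-=\{(a,\tau^m+b):\deg a<2m/3,\ \deg b<m\},$$
and let $T^-\subset T_j$ be its strict localization at $(0,\tau^m)$. Since $m\ge21$, the space $W^-$ realizes arbitrary 2-jets at any two points. So $T^-$ meets the removed divisor generically transversally. Apply Lemma 1 to the Galois closures of the cyclic $\ell$-power covers of $Y_j$. It shows that $H^1(Y_j)\to H^1(Y_j|_{T^-})$ is injective.

Rescaling $\tau$ gives a $\mathbb G_m$-action on $W^-$ with positive weights. By (F4), $H^1\Phi_{v_j}(\mathcal E[\nu])$ agrees on $T^-$, up to constant kernel and cokernel, with the equivariant lisse sheaf $R^1(W^-\times\mathbb A^1\to W^-)_!\mathcal E[\nu]$. So $Y_j|_{T^-}$ is dominated by a tower of abelian covers of exponent $\nu$ over the restriction of an equivariant finite cover.

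By (F1), applied to $H^1(-,\mathbb Z/\nu)$, each step of this tower extends over the complement of the divisor in $W^-$. By the Künneth formula, it becomes equivariant after composing the action with the $\nu$-th power map. So the induction can continue.

Thus $H^1(Y_j|_{T^-})$ injects into $H^1(Y\times_{W^-}T^-)$ for a smooth equivariant variety $Y$. By (F1) this group is $H^1(Y)$, and (F3) proves the claim.

**Step 5: conclusion.** Consider a term of degree $i$ in (4). By (5), the factors $1,\dots,e$ all have degree at least $1$. So at most $i-e$ of them have degree at least $2$. The remaining ones, at least $2e-i$ in number, each have weight at least $1$. ∎

**Lemma 7.** The groups $H^*_c(\Pi\setminus0,\mathcal H^i\mathcal K)$ have weights at least $2e-i$.

*Proof.* Restrict to a normal connected stratum on which $\mathcal H^i\mathcal K$ is lisse. The roots of unity in Lemma 6 have bounded degree over $\mathbb Q_\ell$, hence bounded order. By Chebotarev's theorem and continuity, all eigenvalues of the geometric monodromy are roots of unity of bounded order. By Burnside's theorem, the semisimplification has finite geometric monodromy.

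On a finite étale cover, the semisimplification is therefore geometrically constant, of weights at least $2e-i$. Now apply (F3). ∎

We can now prove the weight bound. By (2) and (F3), $H^i(X_{\bar k},\mathcal F)$ has weights $\ge i-e$. This suffices for $i\ge2e$.

By (2), $\mathcal F[N-c]$ is perverse. The fibres of $f$ have dimension at most $c$, so $\mathcal K\in{}^pD^{\ge N-2c}$. Restriction to a hyperplane lowers this bound by at most one. Hence $\mathcal K|_\Pi\in{}^pD^{\ge2e}$, and Artin vanishing gives $H^i_c(\Pi,\mathcal K)=0$ for $i<2e$. These estimates are in [BBD, §§4.1–4.2].

For $i<2e$, (F1) now gives
$$H^i(X_{\bar k},\mathcal F)=H^i(\mathcal K_0)\hookrightarrow H^{i+1}_c(\Pi\setminus0,\mathcal K).$$
By Lemma 7 the target has weights $\ge2e-i-1$. Averaging this with the bound $i-e$ gives $(e-1)/2$. ∎

## 6. The dimension bound in Theorem 3

We follow Katz's method [Ka2]. Stratify each $Z_J$ according to which fibres over the $v_j$ are nodal. This gives at most $4^e$ smooth strata in all.

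The strata are affine. Indeed, the pairs $(w,\lambda)$ with a singularity outside $\Sigma$ form a closed set, because $\operatorname{ord}_u\Delta$ is constant for $u\in\Sigma$. This set is the quasi-finite image of a scheme defined by three equations in two further variables, so it is a divisor.

By (2) and duality, it suffices to bound the Betti numbers of the restriction $Y$ of any $\mathcal T^J$ to a stratum. Let $Y_i$ be its $i$-dimensional section by generic affine-linear equations in $(w,\lambda)$. Deligne's weak Lefschetz theorem [Ka1, 3.4.1] says that restriction to $Y_i$ is bijective in degrees below $i$ and injective in degree $i$. Hence
$$\dim H^i(Y)\le|\chi_c(Y_i)|+|\chi_c(Y_{i-1})|.$$

Outside $\Sigma$, write the discriminant as $f_1f_2^2$, where the monic polynomials $f_1$ and $f_2$ record the fibres of types $I_1$ and II. Stratify further by $\deg f_2$. Let $R_1,R_2$ be the permutation sheaves on the roots of $f_1,f_2$.

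Call a monodromy element *wild* if it has $p$-power order and lies in a boundary inertia group on every normal compactification. We use two theorems.

- Virtual sheaves whose Brauer traces vanish on wild elements are preserved by direct image with compact support (Vidal [Vi]; see also [Gu]).
- Such virtual sheaves have Euler characteristic zero (Deligne–Illusie [Il]).

Let $\ell'$ be a prime dividing $n$. Wild elements act trivially on $\mathcal E[\ell']$ over both the good and the nodal locus. This is because $p\nmid6\ell'$, so the modular covers and quadratic twists involved have inertia of order prime to $p$. By Vidal's theorem, $V/\ell'$ has the same wild Brauer traces as
$$R_1+2R_2+2|\Sigma(\bar k)|-4.$$

A wild element $\sigma$ has order prime to $|H|$, so it has a fixed point on $\mathcal T^J$. If it has $c_i$ cycles on the roots of $f_i$, its number of fixed points is therefore
$$|H|^{2|\Sigma(\bar k)|-4+2|J|}\cdot|H|^{c_1+2c_2}.$$
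The second factor counts the fixed points of $\sigma$ on the cover $Y'$ that parametrizes factorizations of $f_1$ into $|H|$ monic factors and of $f_2$ into $|H|^2$ monic factors. So the two Euler characteristics differ by the first factor, which is at most $C^d$.

Fixing the degrees of the factors divides $Y'$ into at most $C^d$ affine varieties. Each is defined in $O(d)$ variables by equations of bounded degree. Here squarefreeness is imposed by a Bézout identity, whose coefficients are made unique by degree bounds.

A closed subvariety of $\mathbb A^m$ defined in degree at most $\delta$ has total compactly supported Betti number at most $3(24\delta+12)^m$ [WZ, §1.1]. This gives the bound $C^d$ for $\mathcal F^+$ and $\mathcal F^0$.

Finally consider $\mathcal F^{\det}$. Let $j$ be the inclusion of the locus of good reduction. The $\ell$-adic version of $V$ is an extension of the orthogonal local system $H^1(\mathbb P^1,j_*V_\ell E_w)$ by the inertia invariants at $\Sigma$. The latter are constant on $X$, by Lemma 2. So $\mathcal F^{\det}$ has geometric order at most $2$, and the same argument applies to the associated tame double cover. This completes the proof of Theorem 3. ∎

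## 7. Proof of Theorem A

Put $s=\lfloor e/8\rfloor$. Call $w\in W(k)$ *typical* if $\Delta(w)$ is not divisible over $\bar k$ by the square of a nonzero form of degree $s$.

For $\Delta(w)\neq0$, let $\Sigma(w)$ consist of $\infty$ and the places over which $S_w$ is singular. Put
$$\mathfrak m(w)=\sum_{u\in\Sigma(w)}(\operatorname{ord}_u\Delta+1)\,u.$$

**Lemma 8.** At most $C^dq^{N-2s/3}$ points of $W(k)$ are atypical. If $w$ is typical, then $\deg\mathfrak m(w)<e$, there is an $I_1$ fibre, and $E_w[\nu]$ has geometric monodromy group $\mathrm{SL}_2(\mathbb Z/\nu)$.

*Proof.* Suppose $\operatorname{ord}\Delta\ge m$ at a point. Either $\operatorname{ord}a\ge m/3$ and $\operatorname{ord}b\ge m/2$, or $(\operatorname{ord}a,\operatorname{ord}b)=(2i,3i)$ with $6i<m$ and there are $m-6i$ further conditions. In both cases the codimension is at least $5m/6$.

So the atypical locus has dimension at most $N+s-5s/3$. It is a projection of a variety defined by cubic equations in $O(d)$ variables, so its degree is at most $C^d$. The count follows.

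For typical $w$, the multiple zeros of $\Delta$ have total multiplicity less than $3s$, and $\deg\mathfrak m(w)\le4s+2<e$. In particular the $j$-invariant has at least $11d$ simple poles.

Let $G$ be the geometric monodromy group, and suppose $\pm G$ is a proper subgroup. Then $j$ factors through a modular curve of degree at most $\nu^3$ that has a cusp of width at least $2$. This gives multiple poles of total order at least $22d/\nu^3>3s$, a contradiction. So $G$ is normal. It contains the transvection at an $I_1$ fibre, and hence is the whole group. ∎

We always have $|\operatorname{Sel}_n(E_w)|\le C^d$, since Selmer classes are tame and unramified outside at most $12d$ geometric points. So atypical points will be negligible.

Let $w$ be typical and put $S=\operatorname{Sel}_n(E_w)$. There is no rational $n$-torsion, so $\operatorname{Sel}_m(E_w)=S[m]$ for $m\mid n$. Suppose $v$ is a good place and $P\in E_w(k_v)$ has order $\nu$. Localization followed by pairing with $2P$ defines
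$$\phi:S\to H^1(k_v,\mu_n)=\mu_n.$$

**Lemma 9.** At such a point $x\in X(k)$, the averages over $\xi\in\Xi$ of $|\mathcal T^\varnothing_x(k)|$ and $|\mathcal T^{[e]}_x(k)|$ are respectively
$$\prod_i|S[n_i]|\qquad\text{and}\qquad\prod_i|S[n_i]|\,\frac{n_i^2}{|\phi(S[n_i])|^2}.$$

*Proof.* We may assume $H=\mathbb Z/m$. Write $E=E_w$. A global class with prescribed localizations at $\Sigma$ has $\prod_{u\in\Sigma}|E(K_u)[m]|=|\Xi|$ identifications with them. Outside $\Sigma$ the Néron fibres are connected, so the Kummer condition is the unramified condition. This proves the first formula.

In the same way, the second average is $m|S'|$. Here $S'$ is the $m$-Selmer group with the unramified condition $L_{\rm ur}$ at $v$ replaced by
$$L_{\rm ord}=\operatorname{im}\bigl(H^1(K_v,\langle P_m\rangle)\to H^1(K_v,E[m])\bigr),\qquad P_m=(\nu/m)P.$$
Both conditions are self-dual. Put $L_0=L_{\rm ur}\cap L_{\rm ord}$. Then $L_0^\perp/L_0=(\mathbb Z/m)^2$, with the two conditions as coordinate axes. By Poitou–Tate duality, the image $\Lambda\subset(\mathbb Z/m)^2$ of the Selmer group with condition $L_0^\perp$ is self-dual. So $|\Lambda|=m$.

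The theta group of $m[0]$ defines local quadratic forms refining the Tate pairings. They vanish on Kummer images, and they sum to zero on global classes [PR, §4].

The form at $v$ also vanishes on $L_{\rm ord}$, because the theta group splits over $\langle P_m\rangle$. To see the splitting, it suffices to give a rational $\langle P_m\rangle$-invariant divisor equivalent to $m[0]$. Take $\sum_{R\in\langle P_m\rangle}[R]$ for odd $m$, and $\sum_R[(n/m)P+R]$ for even $m$.

Hence $xy=0$ for all $(x,y)\in\Lambda$. Let $\mathfrak a,\mathfrak b$ be the two projections of $\Lambda$. Working one prime at a time, some element of $\Lambda$ generates both, so $\mathfrak a\mathfrak b=0$. Then $|\mathfrak a||\mathfrak b|\le m$, which forces $\Lambda=\mathfrak a\oplus\mathfrak b$.

Therefore $|\mathfrak a|=|\phi(S[m])|$ and $|S'|/|S[m]|=|\mathfrak b|/|\mathfrak a|=m/|\phi(S[m])|^2$. ∎

Let $C_w$ be the curve of points of exact order $\nu$ on the good fibres of $S_w$. Each $z\in C_w(\mathbb F_{q^e})$ defines a homomorphism $\phi_z\in\operatorname{Hom}(S,\mu_n)$ as above.

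**Lemma 10.** For typical $w$, each element of $\operatorname{Hom}(S,\mu_n)$ equals $\phi_z$ for $q^e/|S|+O(Cd\,q^{e/2})$ points $z$.

*Proof.* By Lemma 8, $C_w$ is geometrically connected. Each $x\in S$ gives a $\mu_n$-torsor on $C_w$, by pairing with the tautological point. By the Weil bound and Fourier inversion, it suffices to show that this torsor is geometrically nontrivial when $x\ne0$.

Suppose it is trivial. Over $\bar k(t)(E_w[\nu])$, the class $x$ is a homomorphism whose image is an $\mathrm{SL}_2$-stable subgroup of $E_w[n]$ orthogonal to a primitive vector. This image is zero. So $x$ comes from an affine action of $\mathrm{SL}_2(\mathbb Z/\nu)$ on $E_w[n]$.

Since $x$ is unramified at an $I_1$ fibre, both elementary unipotent subgroups have fixed points. Their fixed sets are affine lines in complementary directions, so they meet. These subgroups generate $\mathrm{SL}_2$, so $x$ is geometrically trivial. As $E_w(\bar k(t))[n]=0$, it follows that $x=0$. ∎

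**Summing the key estimate.** Group the minimal equations $w$ with $\deg\mathfrak m(w)<e$ according to $\mathfrak m=\mathfrak m(w)$ and the $(\mathcal O/\mathfrak m)^\times$-orbit $\Omega$ of $w\bmod\mathfrak m$. Minimality depends only on these data. Each group is described by a variety $X$ as in §3, and each pair $(w,P)$ occurs $|(\mathcal O/\mathfrak m)^\times|/|\Omega|$ times in $X(k)$.

After division by this multiplicity, the error in (3) is at most
$$C^dq^{-(e-1)/4}\cdot|\Omega|\,q^{N-2c}.$$
The last factor counts the $w\in W(k)$ that reduce into $\Omega$. A given $w$ is counted for at most $2^{12d}$ choices of $\mathfrak m$. So the total error is at most $C^dq^{N-(e-1)/4}$.

Now average over $\xi$ and $v$. Discard the atypical $w$ using Lemma 8. For each remaining $w$, discard its at most $12d$ bad places, and the $O(Cq^{e/2})$ points $z$ that do not lie over a place of degree $e$. Lemmas 9 and 10 give
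$$|H|\,\mathcal M(H)=\operatorname{Avg}_w\operatorname{Avg}_{\phi\in\operatorname{Hom}(S,\mu_n)}\prod_i|S[n_i]|\frac{n_i^2}{|\phi(S[n_i])|^2}+O(C^dq^{-e/13}).\tag{6}$$
Here $w$ runs over the typical minimal equations and $\mathcal M(H)=\operatorname{Avg}_w|\operatorname{Hom}(H,S)|$. We have used that there are at least $q^N/2$ such equations when $q$ is large.

**Solving the relation.** For $h=(h_i)\in\bigoplus_i(\mathbb Z/n_i)^2$, let $k_i$ be the greatest common divisor of $n_i$ and the two entries of $h_i$. Put $H_h=H/\langle(k_1,\dots,k_r)\rangle$.

The product $\prod_in_i^2/|\phi(S[n_i])|^2$ counts the $h$ for which $\phi$ kills $\sum_ik_iS[n_i]$. For fixed $h$, this happens with probability $1/|\sum_ik_iS[n_i]|$. Moreover
$$\frac{\prod_i|S[n_i]|}{|\sum_ik_iS[n_i]|}=|\operatorname{Hom}(H_h,S)|.$$
So (6) becomes
$$(|H|-1)\,\mathcal M(H)=\sum_{h\ne0}\mathcal M(H_h)+O(C^dq^{-e/13}).\tag{7}$$
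Every $H_h$ on the right is smaller than $H$, and $\mathcal M(0)=1$.

Let $\mathcal L(H)$ be the number of Lagrangian subgroups of the symplectic group $H\oplus H^\vee$. It satisfies (7) with no error term. Indeed, count pairs consisting of a Lagrangian and a nonzero element $h$ of it. Each Lagrangian has order $|H|$. The group $\prod_i\mathrm{SL}_2(\mathbb Z/n_i)$ moves $h$ to $((k_i),0)$, so $h^\perp/\langle h\rangle\cong H_h\oplus H_h^\vee$.

A Lagrangian is determined by its projection $B\subset H$ together with a symmetric $\mathbb Q/\mathbb Z$-valued bilinear form on $B$. Hence $\mathcal L(H)=\sum_{B\subset H}|\operatorname{Sym}^2B|$.

Since $e$ is proportional to $d$, the error in (7) is $O(q^{-\gamma d})$ once $q$ is large. Induction on $|H|$ gives
$$\mathcal M(H)=\sum_{B\subset H}|\operatorname{Sym}^2B|+O(q^{-\gamma d}).$$
Finally $|\operatorname{Hom}(H,S)|=|\operatorname{Hom}(S,H)|=\sum_{B\subset H}|\operatorname{Surj}(S,B)|$. A second induction gives the stated moments, for the average over typical minimal equations.

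A curve has $(q-1)/|\operatorname{Aut}E|$ minimal equations. This number is $(q-1)/2$ for typical curves and at least $(q-1)/6$ for all curves. By Lemma 8, the same asymptotic therefore holds for $\operatorname{Avg}_d$. ∎

## 8. Proof of Theorem B

Take $n=\ell$ and $H=\mathbb Z/\ell$. The root number of $E_w$ is $\det(-\mathrm{Fr})$ on the orthogonal space $H^1(\mathbb P^1_{\bar k},j_*V_\ell E_w)$. By the last paragraph of §6, the trace of Frobenius on $\mathcal F^{\det}$ is the root number times a root of unity that depends only on $(\mathfrak m,w_0)$.

Theorem 3 therefore bounds the sum of the root numbers over $X(k)$ by $C^dq^{N-c-(e-1)/4}$. Sum over $(\mathfrak m,\Omega)$ and $v$ as in §7, using $|C_w(\mathbb F_{q^e})|=q^e+O(Cd\,q^{e/2})$. The average root number tends to $0$.

Let $\rho=\dim_{\mathbb F_\ell}\operatorname{Sel}_\ell(E)$. For typical curves, the Cassels–Tate pairing shows that $\rho$ has the same parity as the corank of $\operatorname{Sel}_{\ell^\infty}(E)$. That corank is $\dim\ker(\mathrm{Fr}-1)$. An orthogonal transformation satisfies $\det(-\mathrm{Fr})=(-1)^{\dim\ker(\mathrm{Fr}-1)}$. So $\rho$ is asymptotically even half the time.

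By Theorem A, $\operatorname{Avg}_d\ell^\rho\to\ell+1$. Since
$$\ell^\rho-\ell^{\,\rho\bmod2}\ge(\ell^2-1)\lfloor\rho/2\rfloor,$$
we obtain
$$\limsup\operatorname{Avg}_d\lfloor\rho/2\rfloor\le\frac{(\ell+1)/2}{\ell^2-1}=\frac1{2(\ell-1)}.$$
All three bounds now follow from $\operatorname{rank}E(K)\le\rho$. ∎
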